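\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\bar{\mathbb{F}}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hadamard quotients and roots in characteristic $p$]{Hadamard quotients and roots of algebraic power series: the case of positive characteristic}
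\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over a field of characteristic $p>0$, the termwise quotient of two algebraic power series is algebraic as soon as its coefficients lie in a finitely generated ring. This settles in positive characteristic a conjecture of Dimitrov, which concerns a rational denominator in one variable. We also prove the analogue of Pisot's $d$-th root conjecture for algebraic series. Both results hold in any number of variables.

The proofs rest on the descent to a finite field of the variety of algebraic relations among the coefficients, and on the intersection of correspondences with graphs of Frobenius.
\end{abstract}
\maketitle

\begin{sloppypar}

\section*{Introduction}

\subsection{} Let $f=\sum a(n)t^n$ and $g=\sum b(n)t^n$ be power series over a field, with $b(n)\neq0$ for all $n$. Their \emph{Hadamard quotient} is the series
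$$h=\sum_{n\ge 0}\frac{a(n)}{b(n)}\,t^n .$$
If $h$ is algebraic, its coefficients lie in a finitely generated ring, by Eisenstein's theorem. Pisot conjectured that, for $f$ and $g$ rational, this condition makes $h$ rational. In characteristic $0$ this is the theorem of Pourchet and van der Poorten \cite{Po}\cite{vdP}\cite{Ru}, later refined by Corvaja and Zannier \cite{CZ}. Pisot's companion conjecture on termwise $d$-th roots was proved by Zannier \cite{Z}, and extended to monic equations by Ferretti and Zannier \cite{FZ}.

\smallskip Algebraic numerators were studied by B\'ezivin \cite{Be}, under restrictions on $g$ and on the field. Dimitrov \cite[Conj. 1.1]{Di} conjectured that, \emph{over any field, if $f$ is algebraic, $g$ is rational, and the coefficients of $h$ lie in a finitely generated ring, then $h$ is algebraic}. His paper deals with the case where $g$ has a dominant pole, and with a second case involving a bound on the radii of convergence of $h$. He points out that in characteristic $p$ the question is open even for two rational series over $\F_q(x)$. Indeed, van der Poorten's proof uses the mixed characteristic of $p$-adic fields, and that of Corvaja and Zannier uses the subspace theorem. Frobenius also produces accidental divisibilities: for instance, $(x+1)^n/(x^n+1)$ equals $1$ whenever $n$ is a power of $p$.

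\medskip We prove this conjecture in characteristic $p$, and go further in three directions. The denominator $g$ may be \emph{any algebraic series}; the number of variables is arbitrary; and it is enough that the $n$-th coefficient of $h$ have $o(n)$ distinct poles. We also prove the corresponding theorem for roots.

\smallskip The method is as follows. The coefficients of an algebraic series are coordinates on an orbit of a finitely generated monoid of Frobenius-semilinear maps. The essential components $Z$ of the closure of this orbit descend to a finite field $\F$. The quotient $a/b$ becomes a rational function on $Z$ with coefficients in a function field $L$ over $\F$, and the arithmetic hypothesis forces its \emph{variables to separate}: it lies in $L\otimes_\F\F(Z)$. Because $\F$ is finite, such functions of bounded degree span a finite-dimensional space. This is exactly what the criterion of algebraicity in characteristic $p$ requires.

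\section{Statement of the main results}

Throughout the paper, $\Omega$ is an algebraically closed field of characteristic $p>0$, and sequences are indexed by $\N^s$ for some $s\geq1$. We set $\|n\|=n_1+\dots+n_s$.

\subsection{Algebraic sequences (reminder)} A sequence $a:\N^s\to\Omega$ will be called \emph{algebraic} if $\sum a(n)t^n$ is algebraic over $\Omega(t_1,\dots,t_s)$. In this definition, $\Omega$ may be replaced by any subfield containing the $a(n)$. Algebraic sequences form a ring under termwise operations \cite{SW}\cite{Ha}. The terms of an algebraic sequence lie in a finitely generated ring (see \S\ref{cartier}).

\subsection{Quotients} Let $K\subset \Omega$ be a finitely generated field. We fix a normal projective model of $K$ and an ample divisor on it, and compute degrees over $\F_p$.

\begin{defn}\label{nu} For $z\in K$, we denote by $\nu(z)$ the sum of the degrees of the prime divisors along which $z$ has a pole, each counted once. If $K$ is finite, we set $\nu=0$.
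\end{defn}

For $K=\F_p(x)$, this is the number of distinct poles of $z$ in $\mathbb P^1(\Fb_p)$.

\begin{thm}\label{T1} Let $a,b:\N^s\to K$ be algebraic sequences, with $b(n)\ne0$ for all $n$, and let $c(n)=a(n)/b(n)$. The following conditions are equivalent:
\begin{enumerate}
\item $c$ is algebraic;
\smallskip\item the $c(n)$ lie in a finitely generated subring of $\Omega$;
\smallskip\item $\nu(c(n))=o(\|n\|)$ as $\|n\|\to\infty$.
\end{enumerate}
\end{thm}

\subsection{Dimitrov's conjectures} Here $s=1$. Besides the conjecture quoted above, \cite[1.8]{Di} proposes variants over a global field $K$, under two weaker hypotheses.

A series $h\in K[[t]]$ is \emph{$A$-analytic} if there are $r_v\in(0,1]$, indexed by the finite places, such that $\prod r_v>0$ and $h$ converges on the disc $|t|_v<r_v$ and maps it to itself. It has \emph{finite height} if the logarithmic height of the vector of its first $N$ coefficients is $O(N)$.

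\begin{cor}\label{C1} \begin{enumerate}
\item Conjecture 1.1 of \cite{Di} holds over every field of characteristic $p$.
\smallskip\item Over a global field of characteristic $p$, an $A$-analytic Hadamard quotient of two algebraic series is algebraic. In particular, parts {\rm(iii)} and {\rm(v)} of \cite[Conj. 1.8]{Di} hold over such fields.
\end{enumerate}
\end{cor}

Part (iii) is the case of a rational denominator, and part (v) is the same statement for diagonals of rational functions. Part (vii) predicts that finite height is sufficient in characteristic $p$. That prediction is false.

\begin{ex}\label{E1} Let $K=\F_p(x)$, $f=\sum_{k\geq0}t^{p^k}$ and $g=\sum_{n\ge0}(x^{n+1}-1)t^n$. Then $f-f^p=t$, the series $g$ is rational, and
$$h=\sum_{k\ge0}\frac{t^{p^k}}{x^{p^k+1}-1}.$$
The coefficients of index $\le N$ have a common denominator of degree at most $\sum_{p^k\le N}(p^k+1)=O(N)$, so that $h$ has finite height. For $k\geq1$, the coefficient of $t^{p^k}$ has $p^k+1$ distinct poles. Hence $h$ is transcendental by Eisenstein's theorem.

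The example shows that $o(\|n\|)$ cannot be replaced by $O(\|n\|)$ in Theorem \ref{T1}. As $g$ has a simple dominant pole, it also shows that finite height is not a sufficient hypothesis in the characteristic $p$ case of \cite[Th. 1.4]{Di}, as stated in the version we cite.
\end{ex}

\subsection{Roots}

\begin{thm}\label{T2} Let $K\subset\Omega$ be a finitely generated field.
\begin{enumerate}
\item Let $a_1,\dots,a_d$ be algebraic sequences. Assume that for every $n\in\N^s$ all the roots of
$$P_n(T)=T^d+a_1(n)T^{d-1}+\dots+a_d(n)$$
lie in $K$. Then there are algebraic sequences $c_1,\dots,c_d$ such that $P_n(T)=\prod_i(T-c_i(n))$ for all $n$.
\smallskip\item If every term of an algebraic sequence $a$ is a $d$-th power in $K$, then $a=c^d$ for some algebraic sequence $c:\N^s\to\Omega$.
\end{enumerate}
\end{thm}

No assumption of separability or tameness is made.

\subsection{Rational series} For rational data, we recover Pisot's two statements in their original form.

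\begin{cor}\label{C2} Let $\sum a(n)t^n$ and $\sum b(n)t^n$ be rational series in one variable over $\Omega$.
\begin{enumerate}
\item If the $b(n)$ are non-zero and the $a(n)/b(n)$ lie in a finitely generated ring, then $\sum (a(n)/b(n))t^n$ is rational.
\smallskip\item If the $a(n)$ are $d$-th powers in a finitely generated field, then there is a rational series $\sum c(n)t^n$ over $\Omega$ with $c(n)^d=a(n)$ for all $n$.
\end{enumerate}
\end{cor}

\section{Cartier operators and orbit closures. A reminder and some complements}

\subsection{}\label{cartier} A \emph{digit} is an element $j\in\{0,\dots,p-1\}^s$. It acts on $\N^s$ by $j\cdot n=pn+j$. This extends to an action of the monoid of words in the digits, with $(uu')\cdot n=u\cdot(u'\cdot n)$. For a word $u$ of length $|u|$, we set
$$(\Lambda_ua)(n)=a(u\cdot n)^{1/p^{|u|}}.$$
We shall use the following criterion, due to Christol \cite{Ch} for one variable over a finite field, and to Sharif--Woodcock \cite{SW} and Harase \cite{Ha} in general.

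\begin{thm}\label{christol} A sequence $a$ is algebraic if and only if it belongs to a finite-dimensional $\Omega$-space of sequences which is stable under $\Lambda_j$ for every digit $j$; equivalently, if and only if the $\Lambda_ua$ span a finite-dimensional space.
\end{thm}

Given finitely many algebraic sequences, choose a basis of a finite-dimensional stable space containing them. This basis defines a map $v:\N^s\to\Omega^r$ such that
\begin{equation}\label{rec} v(j\cdot n)=\varphi_j(v(n)),\qquad \varphi_j(y)=M_j\,y^{(p)}.\end{equation}
Here $M_j$ is a matrix, which need not be invertible, and $y^{(p)}$ is obtained by raising the coordinates of $y$ to the power $p$. In particular, the coordinates of all the $v(n)$ lie in the ring generated by the entries of $v(0)$ and of the $M_j$.

Define $\varphi_u$ for every word by $\varphi_{uu'}=\varphi_u\circ\varphi_{u'}$. Each of the given sequences can be written $a=\alpha\circ v$, with $\alpha$ a linear form. Let $\alpha_u$ be the linear form such that $\alpha_u(y)^{p^{|u|}}=\alpha(\varphi_u(y))$. Then
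\begin{equation}\label{forms} \Lambda_ua=\alpha_u\circ v,\qquad (\alpha_{uu'})^{p^{|u'|}}=\alpha_u\circ\varphi_{u'}.\end{equation}
If $\alpha$ and the $M_j$ have coefficients in a field $K$, then $\alpha_u$ has coefficients in $K^{1/p^{|u|}}$.

\subsection{} Let $X\subset\Omega^r$ be the Zariski closure of $v(\N^s)$. It is stable under the $\varphi_j$.

\begin{defn} An irreducible component $Z$ of $X$ is \emph{recurrent} if $\overline{\varphi_w(Z)}=Z$ for some non-empty word $w$.
\end{defn}

\begin{lemma}\label{recurrent} Every irreducible component of $X$ is of the form $\overline{\varphi_{u}(Z)}$, for some word $u$ and some recurrent component $Z$.
\end{lemma}

\begin{proof} Every $n$ can be written $j\cdot m$, so $X=\bigcup_j\overline{\varphi_j(X)}$. Each component is therefore equal to $\overline{\varphi_j(Z')}$ for some digit $j$ and some component $Z'$. Apply this to $Z'$, and so on. Some component occurs twice, and it is recurrent.
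\end{proof}

\subsection{}\label{lang} We recall a consequence of Lang's theorem \cite{La}. Let $Q>1$ be a power of $p$, and let $\varphi$ be an additive bijection of a finite-dimensional vector space over an algebraically closed field, such that $\varphi(\lambda y)=\lambda^Q\varphi(y)$. Then the space has a basis of vectors fixed by $\varphi$.

\begin{prop}\label{descent} Assume that $\Omega$ is algebraic over a finitely generated field $K_0$. Let $Z$ be a recurrent component, and let $W\subset\Omega^r$ be its linear span. There exist linear coordinates $y_1,\dots,y_m$ on $W$ and a finite extension $K$ of $K_0$ with the following properties, where $\F$ denotes the algebraic closure of $\F_p$ in $K$, and $q=|\F|$.
\begin{enumerate}
\item In these coordinates, $Z$ comes from a geometrically integral variety over $\F$.
\smallskip\item There is a word $w$ with $p^{|w|}=q$ such that $\varphi_w(y)=y^{(q)}$ on $W$.
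\smallskip\item The set $\sO=Z\cap v(\N^s)$ is contained in $K^m$, is dense in $Z$, and is stable under $y\mapsto y^{(q)}$.
\smallskip\item For each of the given sequences $\alpha\circ v$ and each word $u$, the restriction of $\alpha_u$ to $W$ has coefficients in $K^{1/p^{|u|}}$.
\end{enumerate}
\end{prop}

\begin{proof} Let $w_0$ be a non-empty word with $\overline{\varphi_{w_0}(Z)}=Z$, and let $Q=p^{|w_0|}$. Then $\varphi_{w_0}(W)$ is a linear subspace of $W$ containing $Z$, so $\varphi_{w_0}$ is bijective on $W$. In a basis of fixed vectors it becomes $y\mapsto y^{(Q)}$. This map is a homeomorphism, so it carries $Z$ onto $Z$.

Raising coefficients to the power $Q$ thus defines a bijection of the ideal of $Z$. Applying \S\ref{lang} to the elements of bounded degree, we see that this ideal is generated by polynomials over $\F_Q$.

Let $K$ be generated over $K_0$ by $\F_Q$ and by the entries of $v(0)$, of the $M_j$, of the forms $\alpha$ and of the chosen basis. Then $q$ is a power of $Q$, and we take for $w$ the corresponding power of $w_0$. The set $\sO$ is dense because $Z$ is a component of the closure of $v(\N^s)$. The other assertions follow from \S\ref{cartier}.
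\end{proof}

\begin{rem} For a solution of a linear differential equation, the analogous descent of the variety of relations to the field of constants is due to Andr\'e \cite{An}.
\end{rem}

\section{Restriction to the graphs of Frobenius}

\subsection{}\label{conv} In \S\S3--5, $\F$ is a finite field with $q$ elements, and unadorned tensor products are over $\F$. An extension of $\F$ is regular if and only if $\F$ is algebraically closed in it. By a \emph{function field} we mean a finitely generated regular extension $L$ of $\F$. We fix a normal projective model $B$ of $L$ and an ample divisor on $B$, which defines $\nu$ on $L$.

For $k\ge0$, we denote by $A\mapsto A_k$ the homomorphism of $\F$-algebras
$$L\otimes L\to L,\qquad x\otimes y\mapsto x\,y^{q^k}.$$
It is the restriction to the graph of the Frobenius map $\Fr_{q^k}:B\to B$.

\subsection{} We begin with a form of Weil's estimate for correspondences on curves. (Hrushovski \cite{Hr} has extended it to higher dimension; we only need curves.)

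\begin{lemma}\label{weil} Let $C$ be a smooth projective geometrically connected curve over $\F_{Q_0}$. Let $D\subset (C\times C)_{\Fb}$ be an irreducible curve whose two projections have degrees $d_1,d_2>0$. For every large enough power $Q$ of $Q_0$, there are at least $Q/(2d_2)$ points $x\in C(\Fb)$ such that $(x,\Fr_Qx)\in D$.
\end{lemma}

\begin{proof} Let $\Gamma$ be the graph of $\Fr_Q$ and $g_C$ the genus of $C$. Since $\Gamma^2=(2-2g_C)Q$, the component of $\Gamma$ orthogonal to the two fibre classes has square $-2g_CQ$. The Hodge index theorem then gives
$$D\cdot\Gamma=d_1Q+d_2+O(\sqrt Q).$$

Let $\pi_1,\pi_2:\tilde D\to C$ be the projections of the normalization of $D$, and let $Q>d_2$. At a point of $\tilde D$ above $(x,y)\in\Gamma$, a local equation of $\Gamma$ pulls back to $\tau\circ\pi_2-\tau\circ\Fr_Q\circ\pi_1$, where $\tau$ is a uniformizer at $y$. The first term has order at most $d_2$, and the second has order at least $Q$. Each point of $\tilde D$ thus contributes at most $d_2$ to $D\cdot\Gamma$. Finally, at most $d_1$ points of $\tilde D$ lie above a given $x$.
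\end{proof}

\begin{prop}\label{graphQ} Let $A,A'\in L\otimes L$. Assume that $A'_k\neq0$ for all $k$, and that $\nu(A_k/A'_k)=o(q^k)$. Then $A/A'\in L\otimes L$.
\end{prop}

\begin{proof} We may assume that $\dim B>0$ and $A\ne0$. Choose a smooth dense open subset $U=\Spec R$ of $B$ such that $A,A'\in R\otimes R$. We regard $G=A/A'$ as a rational function on $U\times U$ over $\Fb$.

Suppose first that each polar prime divisor of $G$ has the form $Y\times U$ or $U\times Y$. Then $G$ becomes regular once these $Y$ and their conjugates are removed from $U$. Hence $G\in L\otimes L$.

Otherwise, some polar prime divisor $\Delta$ dominates both factors. We shall derive a contradiction. Let $\mathcal U$ be the complement in $U\times U$ of the other components of $\dv G$. On $\mathcal U$, the function $1/G$ is regular, and its zero set is $\Delta\cap\mathcal U$.

Choose $(x_0,y_0)\in\Delta\cap\mathcal U$ such that $\Delta$ contains neither $U\times\{y_0\}$ nor $\{x_0\}\times U$. Then choose $x_1,y_1$ with $(x_1,y_0),(x_0,y_1)\notin\Delta$. There is an irreducible curve $C_0\subset U_{\Fb}$ through $x_0,y_0,x_1,y_1$. Let $C$ be its smooth projective model. The curve $C$ and its map to $B$ are defined over some $\F_{q^l}$.

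The pull-back of $1/G$ to $C\times C$ is regular and vanishes at a point above $(x_0,y_0)$. It does not vanish identically on either fibre through that point. Hence its zero locus has a component $D$ through that point which dominates both factors. All but finitely many points of $D$ map into $\Delta\cap\mathcal U$. By Lemma \ref{weil}, there is $\epsilon>0$ such that, for every large multiple $k$ of $l$, at least $\epsilon q^k$ points $x\in C_0$ satisfy
$$(x,\Fr_{q^k}x)\in\Delta\cap\mathcal U.$$

Near such a point $x$, the restriction $G'$ of $1/G$ to the graph of $\Fr_{q^k}$ is regular, and $A_kG'=A'_k\neq0$. Hence the polar locus of $A_k/A'_k$ coincides near $x$ with $\{x'\,:\,(x',\Fr_{q^k}x')\in\Delta\}$. This set contains $x$. For large $k$ it does not contain $C_0$, because $\Delta\cap(C_0\times C_0)$ is a proper closed subset of $C_0\times C_0$, and so contains only finitely many of the graphs.

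Thus $C_0$ meets the reduced polar divisor of $A_k/A_k'$ in at least $\epsilon q^k$ isolated points. By B\'ezout's inequality in a fixed projective embedding of $B$, the number of such points is $O(\nu(A_k/A_k'))$. This contradicts the hypothesis.
\end{proof}

\subsection{} For roots, we use three copies of $L$. Let $L_1,L_2,L_3$ be the images of $L$ in an algebraic closure $\mathbb U$ of the fraction field of $L\otimes L\otimes L$. Bars denote algebraic closures in $\mathbb U$. The next lemma is familiar from the model theory of difference fields \cite{CH}; we include its proof.

\begin{lemma}\label{three} $\ \overline{L_1L_2}\,\cap\,\big(\overline{L_3L_1}\cdot\overline{L_2L_3}\big)=\bar L_1\bar L_2$.
\end{lemma}

\begin{proof} Let $\theta$ belong to the left hand side, and let $x$ be a transcendence basis of $L_3$ over $\F$. We can write
$$\theta=\frac{\sum e_if_i}{\sum e_i'f_i'},$$
where the $e_i,e'_i$ are integral over $L_1[x]$ and the $f_i,f'_i$ are integral over $L_2[x]$.

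Put $E=\overline{L_1L_2}$. Consider the $E$-algebra generated by $x$, by these elements, and by the inverse of $\sum e'_if'_i$. Its spectrum dominates the affine space $\Spec E[x]$, in which the points with coordinates in $\Fb$ are dense. Hence this algebra has an $E$-homomorphism to $E$ which sends the elements of $x$ into $\Fb$. This homomorphism fixes $\theta$, sends $e_i,e_i'$ into $\bar L_1$, and sends $f_i,f_i'$ into $\bar L_2$. So $\theta\in\bar L_1\bar L_2$. The other inclusion is clear.
\end{proof}

\begin{prop}\label{graphR} Let $P\in(L\otimes L)[T]$ be monic. Assume that $P_k\in L[T]$ splits into linear factors over $L$ for every $k\geq 0$. Then $P$ splits over $\bar L\otimes_{\Fb}\bar L$.
\end{prop}

\begin{proof} Choose a normal finitely generated $\F$-algebra $R$ with fraction field $L$, such that $P\in(R\otimes R)[T]$. Each $P_k$ then splits over $R$. Let $R_i\subset L_i$ be the copies of $R$, and let $P_{12},P_{23},P_{31}\in\mathbb U[T]$ be the corresponding copies of $P$.

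The ring $\bar L\otimes_{\Fb}\bar L$ is a normal domain, being a filtered union of localizations of smooth integral $\Fb$-algebras. Its fraction field is $\bar L_1\bar L_2$. It is therefore enough to show that the roots of $P_{12}$ lie in $\bar L_1\bar L_2$. Assume that one of them does not.

\smallskip The field $\overline{L_3L_1}\cdot\overline{L_2L_3}$ is perfect. By Lemma \ref{three}, there is an automorphism $\tau$ of $\mathbb U$ over this field which moves a root of $P_{12}$. It fixes $\Fb$, the $L_i$, and the roots of $P_{23}$ and $P_{31}$.

Let $\rho$ be an automorphism of $\mathbb U$ over $\Fb$ which induces the cyclic permutation $L_1\to L_2\to L_3\to L_1$. On the roots of $P_{12}$ we have $(\tau\rho)^3=\tau\rho^3$. Hence there are $\psi\in\{\rho,\tau\rho\}$ and a root $\theta$ of $P_{12}$ such that
$$\psi^3(\theta)\neq\theta.$$

Let $N$ be the field generated by $L_1,L_2,L_3$ and the roots of $P_{12},P_{23},P_{31}$. Let $\F'$ be the algebraic closure of $\F$ in $N$; it is a finite field. The automorphism $\psi$ preserves $N$ and has finite order $e$ on it. Let $S\subset N$ be the $\F'$-algebra generated by the $R_i$, the roots, and the inverses of the elements $\psi^i(\psi^3(\theta)-\theta)$. It is finitely generated, geometrically integral over $\F'$, and stable under $\psi$.

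Twisting $\Spec S$ by $\psi$ gives a geometrically integral variety over $\F'$. For $Q=|\F'|^l$ with $l\equiv1 \bmod e$, its $\F_Q$-points are the $\F'$-homomorphisms $\pi:S\to\Fb$ such that
$$\pi(\psi(f))=\pi(f)^Q\qquad\text{for all }f\in S.$$
By the Lang--Weil estimate \cite{LW}, such a $\pi$ exists when $l$ is large.

Write $Q=q^k$ and identify $R$ with $R_1$. The displayed relation gives $\pi(P_{12})=\pi(P_k)$. Since $\psi^3$ is the identity on $R_1$, it also gives $\pi(R_1)\subset\F_{Q^3}$. As $P_k$ splits over $R_1$, the root $\pi(\theta)$ lies in $\F_{Q^3}$. But $\pi(\theta)^{Q^3}=\pi(\psi^3(\theta))\neq\pi(\theta)$, a contradiction.
\end{proof}

\begin{rem} The Lang--Weil estimate is also the source of the local obstructions in Zannier's proof of the $d$-th root conjecture \cite{Z}.
\end{rem}

\section{Two finiteness lemmas}

Let $L$ be a function field over $\F$, and let $V\subset L$ be a finite-dimensional $\F$-subspace. For a Weil divisor $D$ on $B$, let $\sL(D)$ be its Riemann--Roch space, which is a finite set. We fix an effective divisor $H$ such that $V\subset\sL(H)$. Both lemmas below are trivial when $L=\F$, so we assume $\dim B>0$ in the proofs.

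\subsection{} We first treat quotients.

\begin{lemma}\label{finQ} There is a finite-dimensional $\F$-subspace $V'\subset L$ with the following property. Let $E/\F$ be any regular extension, and let $A,A'\in V\otimes E$ with $A'\neq0$. If $A/A'\in L\otimes E$, then $A/A'\in V'\otimes E$.
\end{lemma}

\begin{proof} Since $E/\F$ is regular, $B_E$ is normal and integral, and every prime divisor $Y$ of $B$ gives a prime divisor $Y_E$ of the same degree. An element of $L\otimes E$ has poles only along such divisors. Hence the polar divisor of $A/A'$ is $D_E$ for some effective divisor $D$ on $B$.

This polar divisor is bounded by the effective divisor $H_E+\dv A'$. Therefore $\deg D\le\deg H$. As $\F$ is finite, $B$ has only finitely many effective divisors of degree at most $\deg H$. Let $D_0$ be their sum. Then $V'=\sL(D_0)$ has the required property, since the formation of $\sL(D_0)$ commutes with extension of the base field.
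\end{proof}

\subsection{} We now treat roots. Fix $d\geq1$.

\begin{lemma}\label{finR} There is a finite-dimensional $\Fb$-subspace $V'\subset\bar L$ with the following property. Let $E/\F$ be any regular extension, and let $P=T^d+A_1T^{d-1}+\dots+A_d$ with $A_i\in V\otimes E$. If $P$ splits over $\bar L\otimes_{\Fb}\bar E$, then its roots lie in $V'\otimes_{\Fb}\bar E$.
\end{lemma}

\begin{proof} Let $p^e\geq d$ and $\delta=p^e\,d!$. We take for $V'$ the $\Fb$-span of the roots of all the monic polynomials of degree at most $\delta$ with coefficients in the finite set $\sL(\delta H)$.

Let $\theta_1,\dots,\theta_d$ be the roots of $P$ in the domain $\bar L\otimes_{\Fb}\bar E$. Let $W\subset\bar L$ be the smallest $\Fb$-subspace such that they all lie in $W\otimes_{\Fb}\bar E$. We have to prove that $W\subset V'$.

\smallskip Choose a finitely generated $\Fb$-algebra $S\subset\bar E$ such that $\theta_i\in W\otimes_{\Fb}S$ for all $i$. By the Nullstellensatz, $W$ is spanned by the elements $(1\otimes\pi)(\theta_i)$, where $\pi$ runs through the $\Fb$-points of $S$. Each of them is a root of a monic polynomial of degree $d$ whose other coefficients lie in $\Fb\cdot V$. It follows that every $z\in W$ has the following two properties.
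\begin{enumerate}
\item[(a)] $z^{p^e}$ is separable over $L$.
\item[(b)] For each prime divisor $Y$ of $B$ and each extension of ${\rm ord}_Y$ to $\bar L$, the order of $z$ is at least $-{\rm ord}_Y H$.
\end{enumerate}

\smallskip Let $\gamma\in\Aut(\bar L/L)$. Since $E/\F$ is regular, some $\gamma'\in\Aut(\bar E/E)$ has the same restriction to $\Fb$. The automorphism $\gamma\otimes\gamma'$ fixes $P$, hence permutes its roots. Therefore $\gamma(W)=W$.

If $\gamma$ is trivial on $\Fb$, we take $\gamma'=1$. If moreover $\gamma\otimes1$ fixes each root, then $\gamma$ is the identity on $W$. Thus $\Aut(\bar L/L\Fb)$ acts on $W$ through a group of order at most $d!$.

Now choose $\gamma_0\in\Aut(\bar L/L)$ inducing $x\mapsto x^q$ on $\Fb$. By \S\ref{lang}, $W$ has a basis fixed by $\gamma_0$. Let $z$ be an element of this basis. Its stabilizer in $\Aut(\bar L/L)$ is closed and contains $\gamma_0$, so it maps onto ${\rm Gal}(\Fb/\F)$. The conjugates of $z$ over $L$ are therefore its conjugates over $L\Fb$, and there are at most $d!$ of them.

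By (a), $z$ has degree at most $\delta$ over $L$. By (b), the coefficients of its minimal polynomial lie in $\sL(\delta H)$. Hence $z\in V'$.
\end{proof}

\section{Separation of variables}

\subsection{} Let $L$ be a function field over $\F$, and let $Z\subset\mathbb A^m$ be a geometrically integral closed subvariety over $\F$. Let $\sO\subset Z(L)$ be a Zariski dense subset, stable under $z\mapsto z^{(q)}$.

A linear form $\alpha=\sum\lambda_iy_i$ with coefficients in $L$ defines an element of $L\otimes\F[Z]$. For $z\in\sO$, we set
$$\alpha[z]=\sum\lambda_i\otimes z_i\ \in\ L\otimes L.$$
With the notation of \S\ref{conv}, we have
\begin{equation}\label{eval} \alpha[z]_k=\alpha(z^{(q^k)}).\end{equation}

\begin{prop}\label{sepQ} Let $\alpha,\beta$ be linear forms over $L$. Assume that for each $z\in\sO$ we have $\beta(z)\ne0$, and
$$\nu\big(\alpha(z^{(q^k)})/\beta(z^{(q^k)})\big)=o(q^k)\qquad(k\to\infty).$$
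Then the rational function $\alpha/\beta$ on $Z_L$ lies in $L\otimes\F(Z)$.
\end{prop}

\begin{proof} Let $V\subset L$ be spanned by the coefficients of $\alpha$ and $\beta$. Let $e_1,\dots,e_l$ be a basis of the space $V'$ of Lemma \ref{finQ}. For $z\in\sO$, Proposition \ref{graphQ} and \eqref{eval} give $\alpha[z]/\beta[z]\in L\otimes L$. By Lemma \ref{finQ}, with $E$ the second factor, this quotient lies in $V'\otimes L$.

Consider the $l+1$ elements $e_1\beta,\dots,e_l\beta,\alpha$ of the free $\F[Z]$-module $L\otimes\F[Z]$. They become linearly dependent at every point of $\sO$. By density, the minors of order $l+1$ of their matrix vanish, so they are linearly dependent over $\F(Z)$. The first $l$ of them are independent, because $L\otimes\F(Z)$ is a domain and $\beta\ne0$. Hence $\alpha/\beta\in V'\otimes\F(Z)$.
\end{proof}

\begin{prop}\label{sepR} Let $P=T^d+\alpha_1T^{d-1}+\dots+\alpha_d$, where the $\alpha_i$ are linear forms over $L$. Assume that the value of $P$ at each point of $\sO$ splits over $L$. Then $P$ splits over $\bar L\otimes_{\Fb}\overline{\F(Z)}$.
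\end{prop}

\begin{proof} Let $V\subset L$ be spanned by the coefficients of the $\alpha_i$, and let $V'$ be given by Lemma \ref{finR}. Let $z\in\sO$. By Proposition \ref{graphR} and \eqref{eval}, the polynomial $P[z]=T^d+\sum\alpha_i[z]T^{d-i}$ splits over $\bar L\otimes_{\Fb}\bar L$. By Lemma \ref{finR}, its roots lie in $V'\otimes_{\Fb}\bar L$.

View $V'$ as an affine space over $\Fb$. The condition $P[z]=\prod_i(T-\theta_i)$ defines a closed subscheme of $Z_{\Fb}\times (V')^d$. We have just seen that every point of $\sO$ lifts to an $\bar L$-point of this subscheme. It therefore dominates $Z_{\Fb}$, and has a point with values in $\overline{\F(Z)}$ above the generic point. This gives the required factorization.
\end{proof}

\section{Proof of the statements of \S 1}

\subsection{Proof of Theorem \ref{T1}} The implication (1)$\Rightarrow$(2) follows from \eqref{rec}.

\smallskip (2)$\Rightarrow$(3). Let $R$ be a finitely generated ring containing the $c(n)$. By generic freeness, there is a dense affine open subset $\Spec R_0$ of the model of $K$ such that the ring $R_0[R]$ is a free $R_0$-module. By faithful flatness, $R_0[R]\cap K=R_0$. So the $c(n)$ lie in $R_0$, and $\nu(c(n))$ is bounded.

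\smallskip (3)$\Rightarrow$(1). We may assume that $\Omega=\bar K$. For a finite extension $K'/K$, we define $\nu$ on $K'$ by normalizing the model and pulling back the ample divisor. On elements of $K$, this increases $\nu$ by a factor at most $[K':K]$. Hence (3) is preserved when $K$ is replaced by $K'$.

Apply \S2 to $a=\alpha\circ v$ and $b=\beta\circ v$. The forms $\beta_u$ vanish at no point $v(n)$. For each component $Z$ of $X$ we thus have rational functions
$$c_{u,Z}=\alpha_u/\beta_u\in\Omega(Z),\qquad\text{with}\quad c_{u,Z}(v(n))=(\Lambda_uc)(n)\ \text{ if }v(n)\in Z.$$
A linear relation which holds among the $c_{u,Z}$ for every $Z$ also holds among the $\Lambda_uc$. By Theorem \ref{christol}, it is enough to prove that \emph{for each $Z$, the $c_{u,Z}$ span a finite-dimensional space}.

Suppose that $Z=\overline{\varphi_{u'}(Z')}$. The map $f\mapsto(f\circ\varphi_{u'})^{1/p^{|u'|}}$ is injective on $\Omega(Z)$, and semilinear with respect to an automorphism of $\Omega$. By \eqref{forms}, it sends $c_{u,Z}$ to $c_{uu',Z'}$. By Lemma \ref{recurrent}, we may therefore assume that $Z$ is recurrent. We enlarge $K$ as in Proposition \ref{descent}, and use the notation of that proposition.

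Fix a word $u$, and let $L=K^{1/p^{|u|}}$. This is a finite extension of $K$ and a function field over $\F$. For $z=v(n)\in\sO$ we have $z^{(q^k)}=v(w^k\cdot n)$, whence
$$c_{u,Z}(z^{(q^k)})=c(uw^k\cdot n)^{1/p^{|u|}}.$$
Now $\|uw^k\cdot n\|=O(q^k)$, and an element of $L$ has the same poles as its positive powers. So (3) gives the hypothesis of Proposition \ref{sepQ}, and $c_{u,Z}\in L\otimes\F(Z)$.

We apply Lemma \ref{finQ} once more, with the factors exchanged. The function field is now $\F(Z)$, the space $V$ is spanned by $y_1,\dots,y_m$, and $E=L$. We obtain $c_{u,Z}\in\Omega\otimes V'$, where $V'\subset\F(Z)$ is a finite-dimensional space \emph{which does not depend on $u$}. \qed

\subsection{Proof of Corollary \ref{C1}} (1) is a special case of Theorem \ref{T1}.

(2) Let $h=\sum c(n)t^n$ be $A$-analytic. Normalize the absolute values by $\log|z|_v=-{\rm ord}_v(z)\deg(v)\log p$. Cauchy's inequality gives $\log|c(n)|_v\le n\log(1/r_v)$. For every finite set $S$ of places, we get
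$$\nu(c(n))\le\sum_{v\in S}\deg v+\frac n{\log p}\sum_{v\notin S}\log(1/r_v).$$
The last sum is arbitrarily small for large $S$. Hence condition (3) of Theorem \ref{T1} holds. For the assertion on part (v), recall that in characteristic $p$ the diagonals of rational functions are exactly the algebraic series \cite{Fu}\cite{DL}. \qed

\subsection{Proof of Theorem \ref{T2}} Item (2) follows from (1), applied to $T^d-a$ after adjoining the $d$-th roots of unity to $K$.

To prove (1), we may assume that $\Omega=\bar K$. Apply \S2 to the sequences $a_i=\alpha_i\circ v$, and set
$$P^u=T^d+(\alpha_1)_uT^{d-1}+\dots+(\alpha_d)_u.$$
The roots of $P^u$ at the point $v(n)$ are the $p^{|u|}$-th roots of the roots of $P_{u\cdot n}$. They lie in $K^{1/p^{|u|}}$.

For each component $Z$ of $X$, let $\Omega[Z]^+$ be the integral closure of $\Omega[Z]$ in an algebraic closure of $\Omega(Z)$. Let $\sV_Z\subset\Omega[Z]^+$ be the $\Omega$-span of the roots of all the $P^u$.

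If $Z,Z'$ are components with $\varphi_{u'}(Z)\subset Z'$, the ring homomorphism $f\mapsto(f\circ\varphi_{u'})^{1/p^{|u'|}}$ extends, by integrality, to a homomorphism
\begin{equation}\label{lift}\mu:\Omega[Z']^+\to\Omega[Z]^+.\end{equation}
By \eqref{forms}, it sends $P^u$ to $P^{uu'}$. Hence it sends $\sV_{Z'}$ into $\sV_Z$. If $\varphi_{u'}(Z)$ is dense in $Z'$, then $\mu$ is injective, since its kernel meets $\Omega[Z']$ trivially.

\smallskip\emph{The spaces $\sV_Z$ are finite-dimensional.} By the last remark and Lemma \ref{recurrent}, we may assume that $Z$ is recurrent. We enlarge $K$ as in Proposition \ref{descent}. By Proposition \ref{sepR}, applied with $L=K^{1/p^{|u|}}$, the polynomial $P^u$ splits over $\Omega\otimes_{\Fb}\overline{\F(Z)}$. We embed this domain once and for all in the algebraic closure of $\Omega(Z)$.

Now apply Lemma \ref{finR} to the function field $\F(Z)$ and the span of $y_1,\dots,y_m$, with $E=L$. The roots of $P^u$ lie in $\Omega\otimes_{\Fb}V'$, where $V'$ is finite-dimensional and independent of $u$. This proves the claim.

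\smallskip\emph{Choice of the roots.} For each digit $j$ and each component $Z$, choose a component $jZ$ containing $\varphi_j(Z)$. Choose also a homomorphism $\mu_{j,Z}:\Omega[jZ]^+\to\Omega[Z]^+$ as in \eqref{lift}.

We define, by induction on $\|n\|$, a component $Z_n$ containing $v(n)$ and an $\Omega$-homomorphism $\ev_n:\Omega[Z_n]^+\to\Omega$ extending evaluation at $v(n)$. For $n=0$, any choice will do. For $n=j\cdot m\neq0$, we set
$$Z_n=jZ_m,\qquad \ev_n(f)=\ev_m(\mu_{j,Z_m}f)^p.$$

For $f\in\sV_Z$, let $[f]$ be the sequence equal to $\ev_n(f)$ if $Z_n=Z$, and to $0$ otherwise. By construction, the equality
$$\Lambda_j[f]=\sum_{Z'\,:\,jZ'=Z}[\mu_{j,Z'}f]$$
holds at every index, except possibly at $0$. Hence the sequences $[f]$, together with the characteristic function of $\{0\}$, span a finite-dimensional space which is stable under the $\Lambda_j$. By Theorem \ref{christol}, they are algebraic.

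Finally, let $\theta_{1,Z},\dots,\theta_{d,Z}\in\sV_Z$ be the roots, with multiplicities, of $P^u$ for $u$ the empty word. The sequences $c_i=\sum_Z[\theta_{i,Z}]$ are algebraic. Applying $\ev_n$ to the factorization over $\Omega[Z_n]^+$ gives $P_n(T)=\prod_i(T-c_i(n))$. \qed

\subsection{Proof of Corollary \ref{C2}} We may discard finitely many terms and argue separately on the residue classes modulo a fixed integer. For fixed $i$, the sequence $\binom ni$ is periodic modulo $p$. We may therefore assume that
$$a(n)=A(\gamma^n),\qquad b(n)=A'(\gamma^n),$$
where $A,A'$ are Laurent polynomials in $y=(y_1,\dots,y_e)$, and the coordinates of $\gamma\in(\Omega^*)^e$ are multiplicatively independent. For every $N\ge1$, the points $\gamma^{Nn}$, $n\in\N$, are Zariski dense in the torus.

If $c$ is algebraic and $k$ is large, the $p^k$ sequences $\Lambda_uc$ with $|u|=k$ are linearly dependent. Raising a relation to the power $p^k$, we find $\lambda_j\in\Omega$, not all zero, such that
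\begin{equation}\label{dep}\sum_{0\le j<p^k}\lambda_j\,c(p^kn+j)=0\qquad\text{for all }n.\end{equation}

(1) By Theorem \ref{T1}, this applies to $c=a/b$. By density, the rational function $\sum\lambda_j(A/A')(\gamma^jy)$ is zero. Evaluating it at $\gamma^n$ gives $\sum\lambda_jc(n+j)=0$ for all $n$.

(2) The termwise $p$-th root of a linear recurrent sequence is linear recurrent. So we may assume that $p\nmid d$, and also that $A\neq0$. By Theorem \ref{T2}, \eqref{dep} holds for some $c$ with $c^d=a$.

Let $Y$ be the union of the prime divisors of the torus along which the order of $A$ is not divisible by $d$. Suppose that $Y\ne\emptyset$. By density, $Y$ is not invariant under translation by $\gamma^j$ for any $j\neq0$. So no quotient of two of the radicals $A(\gamma^jy)^{1/d}$ lies in $\Omega(y)$. By Kummer theory, these radicals are linearly independent. Hence
$$\prod_{(\zeta_j)}\ \sum_{0\le j<p^k}\lambda_j\,\zeta_j\,A(\gamma^jy)^{1/d},$$
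where the $\zeta_j$ run through the $d$-th roots of unity, is a non-zero Laurent polynomial. By \eqref{dep}, it vanishes at all the points $\gamma^{p^kn}$, which is absurd.

Thus $Y=\emptyset$, and $A$ is a monomial times the $d$-th power of a Laurent polynomial. This gives the required rational series. \qed

\subsection{Final remarks} (1) The assumption that $b$ never vanishes can be removed from Theorem \ref{T1}, if one sets $c(n)=0$ when $b(n)=0$. Indeed, by a theorem of Adamczewski and Bell \cite{AB}, which extends that of Derksen \cite{De}, the zero set of $b$ is $p$-automatic. Its characteristic function $\chi$ is therefore algebraic, and one applies the theorem to $(1-\chi)a$ and $b+\chi$.

\smallskip (2) In Theorem \ref{T2} (1), all the roots of $P_n$ are assumed to lie in $K$. We do not prove here that one root in $K$ for each $n$ yields one algebraic sequence of roots, which would be the exact analogue of \cite{FZ}.

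\smallskip (3) The method is specific to characteristic $p$. Lemmas \ref{finQ} and \ref{finR} depend on the finiteness of the field of constants. Over an infinite field of constants, the functions $1/(x-\lambda)$ already contradict the conclusion of Lemma \ref{finQ}.

\end{sloppypar}

\begin{thebibliography}{vdP}

\bibitem[AB]{AB} B. Adamczewski, J. Bell, On vanishing coefficients of algebraic power series over fields of positive characteristic, Invent. Math. 187 (2012), 343--393.

\bibitem[An]{An} Y. Andr\'e, Solution algebras of differential equations and quasi-homogeneous varieties: a new differential Galois correspondence, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 449--467.

\bibitem[Be]{Be} J.-P. B\'ezivin, Quotients de fonctions enti\`eres et quotients de Hadamard de s\'eries formelles, Ann. Inst. Fourier 39 (1989), 737--752.

\bibitem[CH]{CH} Z. Chatzidakis, E. Hrushovski, Model theory of difference fields, Trans. Amer. Math. Soc. 351 (1999), 2997--3071.

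\bibitem[Ch]{Ch} G. Christol, Ensembles presque p\'eriodiques $k$-reconnaissables, Theoret. Comput. Sci. 9 (1979), 141--145.

\bibitem[CZ]{CZ} P. Corvaja, U. Zannier, Finiteness of integral values for the ratio of two linear recurrences, Invent. Math. 149 (2002), 431--451.

\bibitem[DL]{DL} J. Denef, L. Lipshitz, Algebraic power series and diagonals, J. Number Theory 26 (1987), 46--67.

\bibitem[De]{De} H. Derksen, A Skolem--Mahler--Lech theorem in positive characteristic and finite automata, Invent. Math. 168 (2007), 175--224.

\bibitem[Di]{Di} V. Dimitrov, A note on a generalization of the Hadamard quotient theorem, arXiv:1309.1920v1 (2013).

\bibitem[FZ]{FZ} A. Ferretti, U. Zannier, Equations in the Hadamard ring of rational functions, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 6 (2007), 457--475.

\bibitem[Fu]{Fu} H. Furstenberg, Algebraic functions over finite fields, J. Algebra 7 (1967), 271--277.

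\bibitem[Ha]{Ha} T. Harase, Algebraic elements in formal power series rings, Israel J. Math. 63 (1988), 281--288.

\bibitem[Hr]{Hr} E. Hrushovski, The elementary theory of the Frobenius automorphisms, arXiv:math/0406514.

\bibitem[La]{La} S. Lang, Algebraic groups over finite fields, Amer. J. Math. 78 (1956), 555--563.

\bibitem[LW]{LW} S. Lang, A. Weil, Number of points of varieties in finite fields, Amer. J. Math. 76 (1954), 819--827.

\bibitem[Po]{Po} Y. Pourchet, Solution du probl\`eme arithm\'etique du quotient de Hadamard de deux fractions rationnelles, C. R. Acad. Sci. Paris S\'er. A 288 (1979), 1055--1057.

\bibitem[Ru]{Ru} R. Rumely, Notes on van der Poorten's proof of the Hadamard quotient theorem I, II, S\'eminaire de Th\'eorie des Nombres, Paris 1986--87, Progr. Math. 75, Birkh\"auser, 1988.

\bibitem[SW]{SW} H. Sharif, C. Woodcock, Algebraic functions over a field of positive characteristic and Hadamard products, J. London Math. Soc. (2) 37 (1988), 395--403.

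\bibitem[vdP]{vdP} A. J. van der Poorten, Solution de la conjecture de Pisot sur le quotient de Hadamard de deux fractions rationnelles, C. R. Acad. Sci. Paris S\'er. I 306 (1988), 97--102.

\bibitem[Z]{Z} U. Zannier, A proof of Pisot's $d$th root conjecture, Ann. of Math. 151 (2000), 375--383.

\end{thebibliography}

\end{document}
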